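\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{{\mathbf k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\perf}{{\rm perf}}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Dim}{Dim}
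\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Lifting and growth of semisimple tensor categories]{Lifting and growth of semisimple symmetric tensor categories in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C$ be a semisimple symmetric tensor category in characteristic $p$, of arbitrary growth, whose Frobenius functor $\Fr_+$ is monoidal. For $p=2$ this condition always holds. We construct a canonical lift of the perfection of $\C$ to the Witt vectors, in which the dimension of each object is its $p$-adic dimension. If $\Fr_+$ is full, this exhibits $\C$ as the reduction of a semisimple symmetric tensor category of characteristic zero. We also prove that an object of $\C$ either generates a Tannakian category, or has $n$-th tensor power of length at least $(n/(5p\log n))^n$ for large $n$. So, for such categories, the hypothesis of exponential growth in the theorem of Coulembier, Etingof and Ostrik can be relaxed to growth $n^{cn}$ with any $c<1$. This range of exponents is optimal.
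\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\kk$ of characteristic $p>0$, with ring of Witt vectors $W$. Etingof, Harman and Ostrik \cite{EHO} showed that the dimension of an object $X$ of a symmetric tensor category over $\kk$ has two canonical refinements $\Dim_\pm(X)\in\Z_p$. They are determined by the following identities in $\mathbb F_p[[z]]$:
\begin{equation}\label{pdim}
\begin{aligned}
\sum_{j\ge0}\dim(S^jX)z^j&=(1-z)^{-\Dim_+(X)},\\
\sum_{j\ge0}\dim(\wedge^jX)z^j&=(1+z)^{\Dim_-(X)}.
\end{aligned}
\end{equation}
It is natural to ask whether these numbers come from a lift of the whole category to characteristic zero. Our first theorem constructs such a lift for a large class of semisimple categories. Our second theorem extends Tannakian reconstruction for semisimple categories far beyond moderate growth.

To state the results, let $\C$ be a semisimple symmetric tensor category over $\kk$. We call $\C$ {\it ordinary} if for all $X,L\in\C$ the $S_p$-module $\Hom(L,X^{\otimes p})$ is a direct sum of trivial and projective modules. In the language of \cite[Section 3.2]{CEO}, this says that the Frobenius functor $\Fr=\Fr_+:\C\to\C$ is monoidal. {\it For $p=2$ every semisimple symmetric tensor category is ordinary.} We call an ordinary category {\it reduced} if $\Fr$ is full. For $p=2$ this means that $\one$ is the only self-dual simple object. In general, let $\C_\perf$ be the category with the objects of $\C$ and with morphisms
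$$
\Hom_\perf(X,Y)=\varinjlim_m\Hom(\Fr^mX,\Fr^mY),
$$
where $\lambda\in\kk$ acts on the $m$-th term as $\lambda^{p^m}$. It contains $\C$, and equals $\C$ exactly when $\C$ is reduced.

By a {\it lift} of $\C$ or $\C_\perf$ over $R=W$ or $W/p^2$ we mean an additive $R$-linear rigid symmetric monoidal category with flat, $p$-adically complete morphism modules, together with a symmetric monoidal equivalence between its reduction modulo $p$ and the given category.

\begin{theorem}\label{lift}
Let $\C$ be an ordinary semisimple symmetric tensor category over $\kk$.

(i) The category $\C_\perf$ has a canonical lift $\wt\C$ over $W$. If $\C$ is reduced, then $\wt\C$ is a lift of $\C$, and $\wt\C[1/p]$ is a semisimple symmetric tensor category over $W[1/p]$ with the same fusion rules as $\C$.

(ii) If $\wt X\in\wt\C$ reduces to $X$, then $\dim(\wt X)=\Dim_+(X)=\Dim_-(X)$.

(iii) Whether or not it is reduced, $\C$ has a lift over $W/p^2$.
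\end{theorem}

For $p\ge5$ some hypothesis is needed. Indeed, the Verlinde category ${\rm Ver}_p$ has irrational Frobenius--Perron dimensions, so by \cite{De} it is not the reduction of a symmetric fusion category.

Write $\ell(X)$ for the length of $X$. Recall that $X$ has {\it moderate growth} if $\ell(X^{\otimes n})$ grows at most exponentially.

\begin{theorem}\label{gap}
Let $X$ be an object of an ordinary semisimple symmetric tensor category over $\kk$. Then either $X$ generates a Tannakian subcategory, or
\begin{equation}\label{count}
\dim\End(X^{\otimes qN})\ \ge\ \frac{(qN)!^2}{q!^{\,2N}\,N!}
\end{equation}
for all $N\ge1$ and all $q=p^m$, $m\ge1$. In the second case
\begin{equation}\label{bell}
\ell(X^{\otimes n})\ \ge\ \Bigl(\frac{n}{5p\log n}\Bigr)^n
\end{equation}
for all $n$ larger than a constant depending only on $p$.
\end{theorem}

In particular, $X$ generates a Tannakian category as soon as $\ell(X^{\otimes n})\le n^{cn}$ for some $c<1$ and infinitely many $n$. The Delannoy category has a generator with $\ell(X^{\otimes n})=n^{(1+o(1))n}$, so the threshold $1$ cannot be raised (Example \ref{del}). The theorem is false in characteristic zero. There the tautological object of Deligne's semisimple category $\Rep(GL_t)$, $t\notin\Z$, has $\ell(X^{\otimes n})=n^{(1/2+o(1))n}$.

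Applying Theorem \ref{gap} to a semisimplification (\cite{EO}) gives a statement about all symmetric tensor categories in characteristic $2$.

\begin{corollary}
Let $X$ be an object of any symmetric tensor category over $\kk$, where $p=2$. Let $b_n$ be the number of indecomposable summands of $X^{\otimes n}$ of nonzero dimension, counted with multiplicity. Then either $b_n$ grows at most exponentially, or $b_n\ge(n/(10\log n))^n$ for all large $n$.
\end{corollary}

Let us compare this with earlier work. Fiber functors in characteristic $p$ have been constructed for fusion categories \cite{O}, for Frobenius exact categories of moderate growth \cite{Co,CEO}, and recently for all finite symmetric tensor categories \cite{CF,OAI}. For an object which is not of moderate growth, \cite[Proposition 4.7]{CEO} gives $\dim\End(X^{\otimes n})\ge n!$. In our setting \eqref{count} improves this to $n!^{\,2-o(1)}$. Semisimple categories of superexponential growth in characteristic $p$ were discovered by Harman and Snowden \cite{HS}. Their examples come from measures on oligomorphic groups, and can be lifted because the measures lift to $\Z_p$. Fusion categories of nonzero global dimension were lifted in \cite[Section 9]{ENO}. Theorem \ref{lift} assumes neither a group nor finiteness. We do not settle the case of non-ordinary categories for odd $p$, or lifting over $W$ for non-reduced categories; see Subsection \ref{questions}.

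The proof of Theorem \ref{lift} treats objects of $\C$ as modules over the affine line, and lifts them to modules over the Witt ring scheme. This follows the idea of the Greenberg functor, and the obstruction groups are computed with Mac Lane's resolution, as in Breen's work \cite{Br} on the additive group. The proof of Theorem \ref{gap} shows that the projector from $X^{\otimes p^m}$ to $\Fr^mX$ is not a finite sum of products of multilinear forms in fewer variables. It combines Serre's product of Bocksteins with a multilinear form of the polynomiality theorem of Erman, Sam and Snowden \cite{ESS}.

Section 2 describes the action of symmetric groups on tensor powers in an ordinary category. Sections 3 and 4, which are independent of each other, contain the proofs of Theorems \ref{lift} and \ref{gap}.

\section{Ordinary tensor categories}

\subsection{Preliminaries}

Tensor categories are as in \cite{EGNO}, so their objects have finite length. From now on $\C$ is a semisimple symmetric tensor category over $\kk$. For an ind-object $Y$ we put $I(Y)=\Hom(\one,Y)$. The invariants and coinvariants of $S_n$ in $X^{\otimes n}$ are denoted by $\Gamma^nX$ and $S^nX$, and $\Sym X=\bigoplus_nS^nX$.

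An object $Y$ with an action of a finite group $G$ decomposes as $\bigoplus_LL\otimes\Hom(L,Y)$, where $L$ runs over the simple objects. We call the $\kk G$-modules $\Hom(L,Y)$ the {\it multiplicity modules} of $Y$. Any $\kk$-linear functor $\Phi$ from finite dimensional $\kk G$-modules to vector spaces can be applied to $Y$, by the rule $\Phi(Y)=\bigoplus_LL\otimes\Phi(\Hom(L,Y))$.

The Frobenius twist $\Fr X$ is the image of $\Gamma^pX\to S^pX$. If $\C$ is ordinary, then $X^{\otimes p}$ is the direct sum of $\Fr X$, with trivial action, and an object with projective multiplicity modules. In this case $\Fr$ is a symmetric tensor functor, semilinear for the Frobenius map of $\kk$ (\cite[Section 3]{CEO}). In particular it is exact and faithful.

\begin{example}
Let $p=2$. The only indecomposable $\kk S_2$-modules are the trivial and the regular one, so $\C$ is ordinary. For simple $L$ the space $I(L\otimes L)$ has dimension at most $1$, so it equals $I(\Fr L)$. Hence $\Fr$ is full if and only if no simple $L\ne\one$ is self-dual.
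\end{example}

\begin{example}\label{del}
The Delannoy category \cite{HSS} is semisimple in every characteristic. Its objects are the summands of the objects $C(\Omega)$, where $\Omega$ is a finite union of orbits of ${\rm Aut}(\mathbb R,<)$ on powers of $\mathbb R$. The group $S_p$ permutes the orbits in $\Omega^p$, and the stabilizer of an orbit is a Young subgroup fixing it pointwise. So this category is ordinary. For $X=C(\mathbb R)$, the object $X^{\otimes n}$ is a sum over the orbits in $\mathbb R^n$. Their number lies between $n!$ and $n^n$, and each contributes length at most $3^n$. Thus $\ell(X^{\otimes n})=n^{(1+o(1))n}$.
\end{example}

\subsection{Young modules}

In the rest of this section $\C$ is ordinary. The next lemma is closely related to the results on locally free objects in \cite{Co}.

\begin{lemma}\label{young}
Let $X\in\C$.

(i) For $q=p^m$, we have $X^{\otimes q}\cong\Fr^mX\oplus N$ as $S_q$-objects. Here the action on $\Fr^mX$ is trivial, and each indecomposable summand of a multiplicity module of $N$ has a vertex which is intransitive on $\{1,\dots,q\}$.

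(ii) For every $n$, each multiplicity module of $X^{\otimes n}$ is a direct summand of a direct sum of modules $\kk[S_n/S_\lambda]$, where the $S_\lambda$ are Young subgroups.
\end{lemma}

\begin{proof}
(i) Let $\Sigma_m=\Sigma_{m-1}\wr S_p\subset S_q$, with $\Sigma_0=1$. Call a $\Sigma_m$-object {\it small} if it is a direct summand of $\kk[\Omega]\otimes Z$, where $Z$ is a $\Sigma_m$-object and $\Omega$ is a finite $\Sigma_m$-set with intransitive stabilizers. Objects induced from intransitive subgroups are small.

We first show, by induction on $m$, that as a $\Sigma_m$-object $X^{\otimes q}$ is the sum of $\Fr^mX$ and a small object. This is clear for $m=0$. Let $X^{\otimes q/p}=F\oplus N'$ be the decomposition for $m-1$, and expand $(F\oplus N')^{\otimes p}$. The mixed terms are induced from intransitive subgroups. Since $\C$ is ordinary, $F^{\otimes p}$ is the sum of $\Fr F$ and an object which is projective relative to the intransitive subgroup $\Sigma_{m-1}^p$. Finally, if $N'$ is a summand of $\kk[\Omega]\otimes Z$, then $N'^{\otimes p}$ is a summand of $\kk[\Omega^p]\otimes Z^{\otimes p}$. If the stabilizer of $(\omega_1,\dots,\omega_p)\in\Omega^p$ were transitive, its subgroup preserving the first block of $q/p$ points would be transitive on that block. But it acts there through the stabilizer of $\omega_1$. So $N'^{\otimes p}$ is small, which completes the induction.

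Let $P\subset\Sigma_m$ be the iterated wreath product of cyclic groups of order $p$. It is a Sylow subgroup of $S_q$. It has a unique system of blocks of each size $p^j$, so $\Sigma_m$ contains its normalizer. Let $M$ be an indecomposable summand of a multiplicity module of $X^{\otimes q}$, with vertex $Q\subset P$. Then $M|_{\Sigma_m}$ has an indecomposable summand with vertex $Q$. By the previous paragraph, either $Q$ is intransitive, or this summand is trivial and $Q=P$. In the latter case $M$ is trivial, by the Green correspondence. In the former case $M|_{\Sigma_m}$ has no trivial summand. So the trivial parts of $X^{\otimes q}$ for $S_q$ and for $\Sigma_m$ are isomorphic, and (i) follows.

(ii) Use induction on $n$. Let $M$ be a nontrivial indecomposable summand of a multiplicity module. Its vertex is intransitive. This follows from (i) if $n$ is a power of $p$, and holds for every $p$-subgroup of $S_n$ otherwise. So $M$ is a summand of the module induced from its restriction to some $S_a\times S_{n-a}$, $0<a<n$. The multiplicity modules of $X^{\otimes a}\otimes X^{\otimes n-a}$ are sums of external products of multiplicity modules of the two factors. Hence the induction hypothesis applies.
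\end{proof}

The modules $\kk[S_n/S_\lambda]$ are the weight spaces of $V^{\otimes n}$ for $V=\kk^n$. So we get the following.

\begin{corollary}\label{transfer}
Let $\Phi'\to\Phi\to\Phi''$ be a complex of $\kk$-linear functors from finite dimensional $\kk S_n$-modules to vector spaces. If it is exact on $V^{\otimes n}$ for every finite dimensional vector space $V$, then it is exact on $X^{\otimes n}$ for every $X\in\C$.
\end{corollary}

\subsection{The Frobenius map on vectors}

Let $B$ be a commutative ind-algebra in $\C$ and $y\in I(Y\otimes B)$. We may also view $y$ as a morphism $Y^*\to B$. The element $y^{\otimes p}$ lies in $I(\Gamma^pY\otimes B)$, and we denote its image in $I(\Fr Y\otimes B)$ by $\phi(y)$. The map $\phi$ is additive and natural in $Y$ and $B$. It satisfies $\phi(y\otimes y')=\phi(y)\otimes\phi(y')$, and $\phi(b)=b^p$ for $b\in I(B)$.

\begin{lemma}\label{reduced}
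Let $B=\Sym E$ with $E\in\C$. If $y:Y^*\to B$ is a monomorphism, then so is $\phi(y)$. In particular, the ring $I(B)$ is reduced.
\end{lemma}

\begin{proof}
The morphism $\phi(y)$ is the composition of $\Fr(y)$, which is a monomorphism, with the multiplication map $\Fr B\subset S^pB\to B$. The latter is the direct sum of the maps $\Fr(S^dE)\to S^{pd}E$. Each of these is obtained by applying a morphism of linear functors to the $S_{pd}$-object $E^{\otimes pd}$. It is injective for vector spaces, since polynomial rings are reduced. So it is injective by Corollary \ref{transfer}. The last statement is the case $Y=\one$.
\end{proof}

\section{The canonical lift}

Throughout this section $\C$ is ordinary.

\subsection{Polynomial maps}

Let ${\rm Poly}$ be the category with the objects of $\C$, in which a morphism $E\to Y$ is an algebra homomorphism $\Sym Y^*\to\Sym E^*$. It has finite products, given by direct sums. We work with presheaves on ${\rm Poly}$. The object $Y$ represents the presheaf
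$$
\ul Y(E)=I(Y\otimes\Sym E^*).
$$
The presheaf $\cO=\ul\one$ is a commutative ring, and $\ul Y$ is an $\cO$-module. For an $\cO$-module $M$, let $M^{[m]}$ denote $M$ with $a\in\cO$ acting as $a^{p^m}$. Thus $\phi^m:\ul Y\to\ul{\Fr^mY}^{[m]}$ is $\cO$-linear.

The following computation is the main step of the construction.

\begin{proposition}\label{ext}
Let $r,m\ge0$ and $X_1,\dots,X_r,Y\in\C$. The complex
$$
\RHom_\cO\bigl(\ul{X_1}\otimes^L_\cO\dots\otimes^L_\cO\ul{X_r},\ \ul Y^{[m]}\bigr)
$$
has cohomology only in degree $0$. This cohomology is identified with $\Hom(\bigotimes_i\Fr^mX_i,Y)$ by sending $f$ to the multilinear map
$$
(x_1,\dots,x_r)\mapsto f(\phi^m(x_1)\otimes\dots\otimes\phi^m(x_r)).
$$
\end{proposition}

\begin{proof}
We use Mac Lane's resolution (\cite[Th\'eor\`eme 6]{ML}; see also \cite[Section 13.2]{L}). To a ring $R$ and an $R$-module $M$ it attaches a resolution of $M$, functorial in the pair $(R,M)$. Each term is a functorial direct summand of a finite direct sum of modules $R[M^a\times R^b]$, where $R[S]$ is the free module on the set $S$. (It is the two-sided bar construction of $R$, $Q(R)$ and $Q(M)$, where $Q$ is the cubical construction.)

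For commutative $R$, evaluating on $R=\Z[t_1,\dots,t_b]$ and $M=R^a$ shows that the differentials and the projectors are given by universal formulas
\begin{equation}\label{formula}
[x;t]\mapsto\sum c(t)\,[x';t'].
\end{equation}
Here $c(t)$ and the entries of $t'$ lie in $\Z[t]$, and the entries of $x'$ are $\Z[t]$-linear combinations of the entries of $x$.

Applied to the pair $(\cO,\ul X)$, this gives a resolution $P(X)$ of $\ul X$. Its terms are summands of finite sums of modules $\cO[\ul E]$ with $E=X^{\oplus a}\oplus\one^{\oplus b}$. These modules are flat and closed under tensor products. They are also projective, since $\Hom_\cO(\cO[\ul E],M)=M(E)$. So the complex in the proposition is
\begin{equation}\label{complex}
I\bigl(Y\otimes K(X_1)\otimes\dots\otimes K(X_r)\bigr),
\end{equation}
where $K(X)$ is the following complex of ind-objects. Its terms are summands of sums of the objects $\Sym(X^*\otimes\kk^a)\otimes\kk[t_1,\dots,t_b]$, and the map \eqref{formula} acts on them by
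$$
g\mapsto\sum c(t)^{p^m}g(x',t').
$$
These maps preserve the degree $d$ in $X^*$. The degree $d$ part of $K(X)$ is $K_d(X^{*\otimes d})$, for a complex $K_d$ of linear functors on $\kk S_d$-modules which does not depend on $\C$.

Take $\C$ to be the category of vector spaces, and $X=V$. Then $\ul V$ is a free $\cO$-module, and $\cO=\cO[\ul 0]$ is projective. So $K(V)$ has cohomology only in degree $0$, and this cohomology is the space of $q$-th powers of linear functions on $V$, where $q=p^m$. Now pass to weight spaces for the diagonal torus of $GL(V)$. We find that $K_d(\kk[S_d/S_\lambda])$ is acyclic unless $d=q$ and $\lambda=(q)$. In that case its cohomology is one-dimensional and lies in degree $0$.

By Lemma \ref{young}, it follows that for any $X\in\C$ the cohomology of $K(X)$ is isomorphic to $\Fr^m(X^*)$, placed in degree $0$. Since $I$ and $\otimes$ are exact, \eqref{complex} has cohomology only in degree $0$, of the same finite dimension as $\Hom(\bigotimes_i\Fr^mX_i,Y)$. It remains to see that the map in the statement is injective. For this, evaluate on the tautological vectors $x_i:X_i^*\to\Sym X_i^*$. Each $\phi^m(x_i)$ is a monomorphism by Lemma \ref{reduced}, hence so is their tensor product.
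\end{proof}

Now put
$$
Y_\infty=\varinjlim\bigl(\ul Y\xrightarrow{\ \phi\ }\ul{\Fr Y}\xrightarrow{\ \phi\ }\ul{\Fr^2Y}\to\cdots\bigr),\qquad \cO_\infty=\one_\infty.
$$
Then $\cO_\infty$ is a presheaf of perfect $\kk$-algebras, and $Y_\infty$ is an $\cO_\infty$-module. A morphism $\bigotimes_iX_i\to Y$ in $\C_\perf$ defines an $\cO_\infty$-multilinear map $\prod_iX_{i,\infty}\to Y_\infty$, compatibly with compositions and permutations.

\begin{corollary}\label{extperf}
This assignment is an isomorphism
$$
\Hom_\perf(X_1\otimes\dots\otimes X_r,Y)\cong\RHom_{\cO_\infty}(X_{1,\infty}\otimes^L\dots\otimes^LX_{r,\infty},\,Y_\infty).
$$
In particular, the right hand side has no cohomology in nonzero degrees.
\end{corollary}

\begin{proof}
Derived tensor products commute with filtered colimits of rings and modules. So the right hand side is the homotopy limit over $l$ of the complexes
$$
\RHom_\cO\Bigl(\ul{\Fr^lX_1}\otimes^L\dots\otimes^L\ul{\Fr^lX_r},\ \varinjlim_{m\ge l}\ul{\Fr^mY}^{[m-l]}\Bigr).
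$$
The terms of the resolutions $P(X)$ are finitely generated projective, so the colimit can be taken outside. By Proposition \ref{ext}, each of these complexes is $\Hom_\perf(\bigotimes_iX_i,Y)$, and the transition maps are the identity.
\end{proof}

\subsection{Construction of the lift}

Let $\cW$ be the presheaf of Witt vectors of $\cO_\infty$. Since $\cO_\infty$ is perfect, $\cW$ is a presheaf of $p$-torsion free, $p$-adically complete $W$-algebras with $\cW/p=\cO_\infty$. Put $\cW_n=\cW/p^n$. By a {\it Witt lift} of $X\in\C$ we mean a $p$-torsion free, $p$-adically complete $\cW$-module $\wt X$ with an isomorphism $\wt X/p\cong X_\infty$.

\begin{lemma}
Every $X\in\C$ has a Witt lift.
\end{lemma}

\begin{proof}
Suppose that $M_n$ is a $\cW_n$-module, flat over $\Z/p^n$, with $M_n/p=X_\infty$. Then $M_n\otimes^L_{\cW_n}\cO_\infty=X_\infty$. The change of rings spectral sequence gives an exact sequence
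$$
\Ext^1_{\cW_{n+1}}(M_n,X_\infty)\to\Hom_{\cO_\infty}(X_\infty,X_\infty)\to\Ext^2_{\cW_n}(M_n,X_\infty),
$$
in which the first map sends an extension to the map induced by multiplication by $p^n$. The last group equals $\Ext^2_{\cO_\infty}(X_\infty,X_\infty)$, which is zero by Corollary \ref{extperf}. So some extension $M_{n+1}$ maps to the identity. It is flat over $\Z/p^{n+1}$, and $M_{n+1}/p^n=M_n$. Starting from $M_1=X_\infty$, we take $\wt X=\varprojlim M_n$.
\end{proof}

Write $\Mult(\wt X_1,\dots,\wt X_r;\wt Y)$ for the $W$-module of $\cW$-multilinear maps $\prod_i\wt X_i\to\wt Y$. For $r=0$ this means $\Hom_\cW(\cW,\wt Y)$.

\begin{lemma}\label{mult}
For any Witt lifts, $\Mult(\wt X_1,\dots,\wt X_r;\wt Y)$ is $p$-torsion free and $p$-adically complete. Its reduction modulo $p$ is $\Hom_\perf(\bigotimes_iX_i,Y)$.
\end{lemma}

\begin{proof}
Let $T$ be the derived tensor product of the $\wt X_i$ over $\cW$. Then $T\otimes^L_\cW\cO_\infty$ is the derived tensor product of the $X_{i,\infty}$. So $\RHom_\cW(T,Y_\infty)$ is $\Hom_\perf(\bigotimes_iX_i,Y)$, by Corollary \ref{extperf}. By induction on $n$, the complex $\RHom_\cW(T,\wt Y/p^n)$ has cohomology only in degree $0$. This cohomology $H_n$ is the module of multilinear maps to $\wt Y/p^n$, and the sequences
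$$
0\to H_a\xrightarrow{\ p^b\ }H_{a+b}\to H_b\to0
$$
are exact. Passing to the inverse limit gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}(i)]
Let $\wt\C$ be the category of all Witt lifts of objects of $\C$, with $\cW$-linear maps as morphisms. It is additive, and by Lemma \ref{mult} its reduction is equivalent to $\C_\perf$.

Given $\wt X_1,\dots,\wt X_r$ with $r\ge0$, choose a Witt lift $\wt Z$ of $Z=\bigotimes_iX_i$. By Lemma \ref{mult} there is $u\in\Mult(\wt X_1,\dots,\wt X_r;\wt Z)$ lifting the identity of $Z$. For any further arguments, substitution of $u$ defines a map
$$
\Mult(\dots,\wt Z,\dots;\wt Y)\to\Mult(\dots,\wt X_1,\dots,\wt X_r,\dots;\wt Y).
$$
It is bijective modulo $p$, hence bijective. So $u$ has the universal property of a tensor product, also in the presence of further arguments. As for modules over a commutative ring, this makes $\wt\C$ a symmetric monoidal category. Its unit is $\cW$, with endomorphism ring $W$, and its constraints reduce to those of $\C$.

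To prove rigidity, lift the evaluation and coevaluation morphisms of $X$. Both zigzag compositions are the identity modulo $p$, so they are invertible. After changing the coevaluation by an automorphism, the first is the identity. The second is then an invertible idempotent, so it is the identity as well.

If $\C$ is reduced, then for simple $L,L'$ the module $\Hom(\wt L,\wt L')$ is free of rank one if $L\cong L'$, and zero otherwise. Isomorphisms lift, so every object of $\wt\C$ is a direct sum of objects $\wt L$, with the same multiplicities as its reduction. This gives the statement about $\wt\C[1/p]$.
\end{proof}

\subsection{The $p$-adic dimensions}

\begin{lemma}\label{divided}
The $S_j$-invariants of $\wt X^{\otimes j}$ exist in $\wt\C$, and form a direct summand whose reduction is $\Gamma^jX$.
\end{lemma}

\begin{proof}
Let $\delta:\wt X^{\otimes j}\to(\wt X^{\otimes j})^{\oplus(j-1)}$ have components $s_i-1$, where the $s_i$ are the simple transpositions. Since $\C$ is semisimple, the reduction of $\delta$ is the direct sum of an isomorphism and a zero map $\Gamma^jX\to Z$. Lift these decompositions, and use the invertible block to clear the off-diagonal blocks. Then $\delta$ becomes the direct sum of an isomorphism and a map $\delta_0:\wt\Gamma\to\wt Z$, where the summand $\wt\Gamma$ reduces to $\Gamma^jX$. We must show that $\delta_0=0$.

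Lift the tautological vector $x\in\ul X(X)$ to $\wt x\in\wt X(X)$. The element $\wt x^{\otimes j}$ is $S_j$-invariant, so it lies in $\wt\Gamma(X)$ and is killed by $\delta_0$. If $\delta_0\ne0$, write $\delta_0=p^a\delta_1$ with $\delta_1$ nonzero modulo $p$. Then $\delta_1$ also kills $\wt x^{\otimes j}$. So for large $m$ a nonzero morphism $\Fr^m\Gamma^jX\to\Fr^mZ$ kills $\phi^m(x^{\otimes j})$. But $x^{\otimes j}$ is the inclusion $(\Gamma^jX)^*=S^jX^*\to\Sym X^*$. Hence $\phi^m(x^{\otimes j})$ is a monomorphism by Lemma \ref{reduced}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}(ii)]
Let $t=\dim\wt X=\dim\wt X^*\in W$. A permutation with $c$ cycles has trace $t^c$ on $\wt X^{*\otimes j}$. So the trace of the symmetrizer, which is the dimension of the invariants, is $\binom{t+j-1}{j}$. By Lemma \ref{divided} this number lies in $W$ and reduces to $\dim\Gamma^jX^*=\dim S^jX$. Comparing with \eqref{pdim}, we see that for $s=\Dim_+(X)-t$ the binomial series $(1-z)^s$ lies in $1+pW[[z]]$. If $s$ were nonzero, of valuation $v$, then
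$$
\binom{s}{p^v}=\frac{s}{p^v}\prod_{0<i<p^v}\frac{s-i}{i}
$$
would be a unit. Hence $t=\Dim_+(X)$.

By Corollary \ref{transfer}, the Koszul complex of $X^*$ is exact in each positive total degree. By \cite[Section 3.4]{EHO} this implies $\Dim_-(X)=\Dim_+(X^*)$, which also equals $t$.
\end{proof}

\subsection{Non-reduced categories}

The following argument is the analogue of the standard lifting of a Frobenius split variety modulo $p^2$.

\begin{proof}[Proof of Theorem \ref{lift}(iii)]
Let $\mathcal D\subset\wt\C/p^2$ be the subcategory with all objects, and with those morphisms whose reduction lies in $\C$. It is a rigid symmetric monoidal subcategory. Put
$$
J(X,Y)=\{f\in\Hom_\perf(X,Y):\ \Tr(gf)=0\text{ for all }g\in\Hom(Y,X)\}.
$$
The trace pairing of the semisimple category $\C$ is nondegenerate, so
$$
\Hom_\perf(X,Y)=\Hom(X,Y)\oplus J(X,Y).
$$
The spaces $J(X,Y)$ are stable under composition and tensor product with morphisms of $\C$. Hence $pJ$ is a tensor ideal of $\mathcal D$. A morphism module of $\mathcal D/pJ$ is an extension of $\Hom(X,Y)$ by itself, in which multiplication by $p$ induces the identity. So it is free over $W/p^2$, and $\mathcal D/pJ$ is a lift of $\C$.
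\end{proof}

\section{The growth of tensor powers}

\subsection{Decomposable functions}

Let $K$ be a field. For a finite set $S$, let $M(S)$ be the space of all functions $\N^S\to K$. Functions of disjoint sets of variables can be multiplied. Let $M^r(S)$ be the span of the products $\prod_{A\in\pi}g_A$, where $\pi$ is a partition of $S$ into at least $r$ nonempty blocks and $g_A\in M(A)$. We call the elements of $M^2(S)$ {\it decomposable}.

For every nonempty $A\subset S$ choose a set $\mathcal B(A)\subset M(A)$ which maps bijectively to a basis of $Q(A)=M(A)/M^2(A)$. A {\it monomial} is a product $\prod_{A\in\pi}g_A$ with all $g_A\in\mathcal B(A)$. The next lemma and its proof are multilinear versions of those in \cite{ESS}.

\begin{lemma}\label{basis}
The monomials form a basis of $M(S)$. Consequently, multiplication gives an isomorphism
\begin{equation}\label{graded}
\bigoplus_{|\pi|=r}\ \bigotimes_{A\in\pi}Q(A)\ \cong\ M^r(S)/M^{r+1}(S),
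\end{equation}
which is equivariant under permutations of $S$.
\end{lemma}

\begin{proof}
By induction on $|S|$, the monomials with at least $r$ factors span $M^r(S)$. We prove linear independence by induction on $|S|$ as well. Given a nontrivial relation, choose a factor $g\in\mathcal B(A)$ occurring in it with $|A|$ maximal. Write the relation as $ga+b=0$, where $g$ occurs in no monomial of $b$. The function $a\in M(S\setminus A)$ is nonzero by the induction hypothesis (it is a nonzero scalar if $A=S$).

Fix the variables in $S\setminus A$ at a point where $a\ne0$. A monomial of $b$ which has $A$ as a block becomes a multiple of an element of $\mathcal B(A)\setminus\{g\}$. By maximality of $|A|$, any other monomial of $b$ has at least two blocks meeting $A$, so it becomes decomposable. This contradicts the independence of $\mathcal B(A)$ in $Q(A)$.
\end{proof}

Now let $K$ have characteristic $p$. Let $q=p^m$ with $m\ge1$, and $S=S'\sqcup S''$ with $|S'|=|S''|=q$.

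\begin{lemma}\label{indec}
Suppose that $g\in M(S)$ is symmetric in the variables of $S'$ and in those of $S''$. If the matrix $\bigl(g(i,\dots,i;j,\dots,j)\bigr)_{i,j\in\N}$ has infinite rank, then $g$ is not decomposable.
\end{lemma}

\begin{proof}
Let $E=(\Z/p)^m$, and let the two factors of $G=E\times E$ act simply transitively on $S'$ and $S''$, respectively. Put $M_0=M(S')\otimes M(S'')\subset M^2(S)$. Passing from a function to the matrix in the statement is a $G$-invariant linear map, and it sends $M_0$ to matrices of finite rank. So there is a $G$-invariant linear functional on $M(S)/M_0$ which is nonzero on the $G$-invariant element $g$. If $g$ is decomposable, it follows that the trivial module is a direct summand of the $KG$-module $U=M^2(S)/M_0$.

Call a block {\it mixed} if it meets both $S'$ and $S''$. The space $M_0$ is spanned by the monomials without mixed blocks. So $U$ has a finite $G$-stable filtration whose quotients are the sums in \eqref{graded}, taken over the partitions with $r\ge2$ blocks which have a mixed block. No such partition is fixed by $G$. Indeed, $E\times1$ fixes $S''$ pointwise, so it would preserve each mixed block, and that block would contain $S'$. For the same reason it would contain $S''$. Therefore the quotients of the filtration are direct sums of modules induced from proper subgroups of $G$.

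Let $w\in H^*(G,K)$ be the product of the Bocksteins of all nonzero classes in $H^1(G,\mathbb F_p)$. It restricts to zero on every proper subgroup. By Shapiro's lemma it kills the cohomology of each quotient of the filtration, so it acts nilpotently on $H^*(G,U)$. But $w$ is a product of nonzero elements of a polynomial subring of $H^*(G,K)$, so it is not nilpotent. Hence $U$ has no trivial direct summand, and $g$ is not decomposable.
\end{proof}

\subsection{Objects of infinite local rank}

We say that $X\in\C$ has {\it infinite local rank} if there are a commutative ind-algebra $B$, a $\kk$-algebra homomorphism $\chi:I(B)\to K$ to a field, and vectors
$$
v_i\in I(X\otimes B),\qquad f_i\in I(X^*\otimes B)\qquad(i\in\N),
$$
such that the matrix $\bigl(\chi(f_j(v_i))\bigr)$ has infinite rank. In the next proposition $\C$ need not be ordinary.

\begin{proposition}\label{lower}
An object $X$ of infinite local rank in a semisimple symmetric tensor category over $\kk$ satisfies \eqref{count}.
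\end{proposition}

\begin{proof}
To $T\in\End(X^{\otimes n})$ attach the function of $2n$ variables
$$
\langle T\rangle(i_1,\dots,i_n;j_1,\dots,j_n)=\chi\bigl((f_{j_1}\otimes\dots\otimes f_{j_n})\,T\,(v_{i_1}\otimes\dots\otimes v_{i_n})\bigr).
$$
The map $T\mapsto\langle T\rangle$ is $\kk$-linear and $S_n\times S_n$-equivariant, and it takes tensor products to products.

By semisimplicity we can write $X^{\otimes q}=F\oplus F'$ as $S_q$-objects, where the action on $F$ is trivial and the multiplicity modules of $F'$ have no trivial summand. Let $e$ be the projector to $F$. Then $\sigma e=e=e\sigma$ for all $\sigma\in S_q$. In a module without trivial summands, invariant vectors pair to zero with invariant covectors. Since $v_i^{\otimes q}$ and $f_j^{\otimes q}$ are invariant, we get
$$
\langle e\rangle(i,\dots,i;j,\dots,j)=\chi\bigl(f_j^{\otimes q}(v_i^{\otimes q})\bigr)=\chi(f_j(v_i))^q.
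$$
Raising the entries of a matrix to the power $q$ raises its minors to the power $q$. So this matrix has infinite rank, and $\langle e\rangle$ is not decomposable, by Lemma \ref{indec}.

Let $n=qN$. Consider the partitions $\pi$ of the $n$ inputs and $n$ outputs into $N$ blocks, each consisting of $q$ inputs and $q$ outputs. Their number is the right hand side of \eqref{count}. Placing a copy of $e$ on each block defines $e_\pi\in\End(X^{\otimes n})$. For every possible block $A$, we may choose $\mathcal B(A)$ to contain the copy of $\langle e\rangle$ on $A$. Then the functions $\langle e_\pi\rangle$ are distinct monomials. By Lemma \ref{basis} they are linearly independent, hence so are the $e_\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}

Suppose first that $X$ has moderate growth. For any $Y\in\C$ we have
$$
\ell(Y)\le\dim\End(Y)\le\ell(Y)^2,
$$
and by duality $\dim\End(X^{\otimes a}\otimes X^{*\otimes b})=\dim\End(X^{\otimes a+b})$. So the subcategory generated by $X$ has moderate growth. By \cite[Theorem 1.2]{CEO}, a Frobenius exact symmetric tensor category of moderate growth in which $\Fr_+$ is monoidal is Tannakian. Semisimple categories are Frobenius exact, so this applies to our subcategory.

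Now suppose that $X$ does not have moderate growth. By \cite[Proposition 4.7(5)]{CEO}, the antisymmetrizer $a_n=\sum_{\sigma\in S_n}{\rm sign}(\sigma)\sigma$ is nonzero on $X^{\otimes n}$ for every $n$. Let $B$ be the symmetric algebra of countably many copies of $X^*\oplus X$, with tautological vectors $v_i,f_i$. Divide $\N$ into consecutive intervals of lengths $1,2,3,\dots$, and let $d_n\in I(B)$ be the principal minor of the matrix $(f_j(v_i))$ on the $n$-th interval.

The product $d_1\cdots d_n$ is multilinear in the vectors which it involves, and corresponds to the endomorphism $a_1\otimes\dots\otimes a_n$. So it is nonzero. By Lemma \ref{reduced} it is not nilpotent. Thus the multiplicative set generated by the $d_n$ does not contain $0$, and is disjoint from some prime ideal of $I(B)$. Taking for $\chi$ the map to the residue field of this prime, we see that $X$ has infinite local rank. Proposition \ref{lower} now gives \eqref{count}.

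Finally, given a large $n$, choose $q=p^m$ with $\log n\le q<p\log n$. Let $n'=qN$ be the largest multiple of $q$ not exceeding $n$. We have $n'!\ge(n')^{n'}\exp(-n')$, $q!\le q^q$, and $N!\le n^{n'/q}\le\exp(n')$. So \eqref{count} implies
$$
\ell(X^{\otimes n})\ge\ell(X^{\otimes n'})\ge\frac{n'!}{q!^{\,N}\sqrt{N!}}\ge\Bigl(\frac{n'}{\exp(3/2)\,p\log n}\Bigr)^{n'}.
$$
Since $n-n'<p\log n$ and $\exp(3/2)<5$, this proves \eqref{bell}. \qed

\subsection{Questions}\label{questions}

The methods above leave three points open.

\begin{question}
Let $p$ be odd. Does \eqref{bell} hold for every object which is not of moderate growth in a semisimple symmetric tensor category over $\kk$, ordinary or not?
\end{question}

By Proposition \ref{lower}, it holds for all objects of infinite local rank.

\begin{question}
Can the right hand side of \eqref{bell} be replaced by $(cn)^n$ for some $c>0$?
\end{question}

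By Example \ref{del}, this would be optimal up to the value of $c$.

\begin{question}
Does every ordinary semisimple symmetric tensor category have a lift over $W$?
\end{question}

Reducedness is not necessary for this: the category $\Rep(\mu_p)$ is not reduced, but it has an obvious lift.

\end{document}
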